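\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Od}{O(\delta^{1-})}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}

\title[H\"older stable recovery of a Lorentzian metric]{H\"older stable recovery of a time-dependent Lorentzian metric from the Dirichlet-to-Neumann map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet-to-Neumann map $\Lambda$ of the wave operator associated with a time-dependent Lorentzian metric $g$, a magnetic field $A$ and a potential $q$ on a cylinder-like manifold. We assume that the medium is known after some time, and that from then on it is observable from the boundary; for instance, it can be Minkowski. We prove that $\Lambda$ determines $g,A,q$ up to a gauge transformation in a H\"older stable way, with any exponent less than one, on compact subsets of the whole region reached by the waves. The unknown part of the medium is not subject to smallness, analyticity, curvature or convexity conditions, and it may have conjugate points. The result applies in particular to large compactly supported perturbations of the Minkowski wave operator.
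\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega$ be a smooth compact connected manifold of dimension $n\ge2$ with non-empty boundary, and let $g$ be a smooth metric of signature $(-,+,\dots,+)$ on $M=[0,T]\times\Omega$. We call $g$ \emph{admissible} if $\d t$ is timelike and the lateral boundary $\Sigma=[0,T]\times\partial\Omega$ is timelike. A domain whose boundary moves slower than the waves takes this form after a change of variables. Given a smooth complex $1$-form $A$ and a smooth complex function $q$, set
\[
P=P_{g,A,q}=\frac{1}{\sqrt{|\det g|}}(\partial_j-\i A_j)\sqrt{|\det g|}\,g^{jk}(\partial_k-\i A_k)+q ,
\]
and write $\Box_g=P_{g,0,0}$. For $f\in C^\infty(\Sigma)$ vanishing near $t=0$, let $u^f$ solve
\[
Pu^f=0\ \text{ in }M,\qquad u^f|_\Sigma=f,\qquad u^f=0\ \text{ near }t=0 .
\]
With $\nu$ the outer unit normal, the Dirichlet-to-Neumann (DN) map is
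\[
\Lambda f=\big(\partial_\nu u^f-\i\langle A,\nu\rangle u^f\big)\big|_\Sigma .
\]

Our subject is the stability of the recovery of $g,A,q$ from $\Lambda$. Stefanov and Yang \cite{SY} raised this problem, and showed that $\Lambda$ determines in a H\"older stable way the boundary jets of the coefficients, the lens relation of $g$, and the light ray transforms of $A$ and $q$. That route does not lead to H\"older estimates in the interior, because light ray transforms are smoothing at timelike covectors; see also \cite{BMO}. We show that the inverse problem itself is nevertheless H\"older stable, for the metric as well as for the lower order terms, when the medium is known at late times.

For time-independent coefficients, uniqueness follows from the boundary control method \cite{BK} and Tataru's unique continuation theorem \cite{Tat}. H\"older stability was proved under conditions on the geodesic flow in \cite{SU,Mon,BZ,SUV}. For time-dependent lower order terms on the Minkowski background, we refer to \cite{St} for uniqueness and to \cite{Sal,Aicha} for logarithmic stability. Krishnan, Rakesh and Senapati \cite{KRS} obtained Lipschitz stability for such terms from data at a final time.

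Time-dependent metrics are harder, since the optimal unique continuation theorem fails \cite{Ali}. Eskin \cite{Esk} proved uniqueness for coefficients analytic in time. Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} recovered a potential on a known manifold under curvature conditions and near the Minkowski geometry. Oksanen, Rakesh and Salo proved that the Minkowski metric is rigid among its compactly supported globally hyperbolic perturbations \cite{ORS1}, and then obtained semiglobal uniqueness results for pairs of metrics \cite{ORS2}, using coordinate systems made of solutions of the eikonal equation. Stability for a formally determined Lorentzian problem is studied in \cite{FO}, and wave speeds with separated variables in \cite{CJLT}. Uniqueness can fail in general \cite{OS}. We are not aware of an earlier stability estimate for a general unknown time-dependent metric which allows large perturbations and conjugate points.

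Our setting is as follows. Fix $0<T_1<T$. We assume that for $t\ge T_1$ the operator equals a known one, $P_*$, with the following observability property: for some $k_0$ and $C_0$,
\begin{equation}\label{obs}
\|v\|_{L^2([T_1,T]\times\Omega)}\le C_0\|\partial_\nu v\|_{C^{k_0}([T_1,T]\times\partial\Omega)}
\end{equation}
for every smooth solution of $P_*v=0$ in $[T_1,T]\times\Omega$ which vanishes on $\Sigma$. This holds for the Minkowski wave operator in any smooth bounded Euclidean domain if $T-T_1$ is large enough. For $t<T_1$ we assume only admissibility and a priori smoothness bounds.

For $x\in M$, let $\tau(x)=\tau_g(x)$ be the latest time at which a signal can leave the boundary and reach $x$:
\[
\tau(x)=\max\{t(y):\ y\in\Sigma,\ y\text{ is in the causal past of }x\},
\]
with $\tau(x)=-\infty$ if there is no such $y$. Set
\[
K_s=K_s(g)=\{\tau\ge s\},\qquad \F_s=\F_s(g)=\{\tau>s\}.
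\]
All the waves $u^f$ are supported in $\F_0$, so the coefficients outside it are invisible. The sets $K_s$, $s>0$, are compact and exhaust $\F_0$.

We measure the error in the data in an arbitrarily weak norm. For two triples $(g,A,q)$, $(\tilde g,\tilde A,\tilde q)$ and any fixed $N\ge1$, let
\begin{equation}\label{delta}
\delta=\sup\Big|\int_\Sigma f'\,(\Lambda-\tilde\Lambda)f\Big| ,
\end{equation}
where $f,f'\in C_0^\infty((0,T)\times\partial\Omega)$ have unit $H^N$ norms and the measure on $\Sigma$ is fixed. The main result is Theorem~\ref{thm1}. It says that for all $s>0$, $m\ge 0$ and $\mu<1$, there is a triple $(\hat g,\hat A,\hat q)$ gauge equivalent to $(\tilde g,\tilde A,\tilde q)$ such that
\begin{equation}\label{main}
\|g-\hat g\|_{C^m(K_s)}+\|A-\hat A\|_{C^m(K_s)}+\|q-\hat q\|_{C^m(K_s)}\le C\delta^\mu .
\end{equation}
The constant is uniform under the a priori bounds, and the two triples are not assumed to be close. The gauge transformations are those of \cite{SY}. If there are no lower order terms, we recover $g$ up to a diffeomorphism only. The knowledge of the medium at late times is essential for our proof (section~\ref{sec_ex} treats early times instead), and we do not reach the exponent $\mu=1$.

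The proof does not invert a light ray transform. It uses the smooth part of a wave just behind its first front. Controlling coefficients on a characteristic surface by a weighted estimate goes back to the method of Bukhgeim and Klibanov \cite{BuK}, in the form given to it by Rakesh and Salo \cite{RS}. The integration over the delay of the wave is taken from \cite{KRS}. Distorted plane waves were used to compare metrics in \cite{ORS1,ORS2}, and fixing coordinates by wave equations is classical in relativity.

We add three ingredients to those ideas. First, every point of $\F_0$ is reached by families of first fronts which are smooth near that point, whatever caustics they develop elsewhere (section~\ref{sec_fronts}). Second, in a suitable gauge the differences of the fronts, of the amplitudes and of the coefficients satisfy a closed system of inequalities with no loss of derivatives (Lemmas~\ref{l_gauge} and~\ref{l_local}). Third, the resulting local estimate can be continued backward in time through all of $\F_0$ (section~\ref{sec_int}).

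\section{Preliminaries}

\subsection{Notation and terminology}
Time is oriented by $t$. Causal curves are Lipschitz curves in $M$, and $J^\pm$ denote the causal future and past. A \emph{future set} is a set containing the causal future of each of its points; $K_s$ and $\F_s$ are examples. We denote by $Z$ a future pointing timelike vector field tangent to $\Sigma$.

Causal curves parametrized by $t$ are uniformly Lipschitz, so the causal relation is closed, also when the metric varies continuously. Hence, for $K$ compact, any neighborhood of $J^\pm_g(K)$ contains $J^\pm_{g'}(K')$ if $g'$ is close to $g$ and $K'$ lies close to $K$. We refer to this as \emph{semicontinuity}. In particular, $\tau$ is upper semicontinuous, and any neighborhood of $K_s$ contains $K_{s'}$ for some $s'<s$.

An operator with principal part $g^{jk}\partial_j\partial_k$, $g$ admissible, and with smooth complex lower order terms will be called admissible. It equals $P_{g,A,q}$ for a unique $A$ and $q$, obtained from its coefficients by algebraic operations and differentiation. Norms of differential operators are norms of their coefficients. We extend $M$ and the coefficients across the boundary when convenient.

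The mixed problem with Dirichlet data is well posed in both time directions \cite[Theorem~24.1.1]{Hor}. If the source is in $H^k$, the boundary data is in $H^{k+1}$, and both vanish before some time, then there is a unique solution in $H^{k+1}$ vanishing before that time. The corresponding estimates are uniform for coefficients in a bounded set, and the solution at $x$ depends only on the data in $J^-(x)$. The same holds for systems with a scalar principal part.

Most of the paper deals with sequences, and we suppress their index. The notation $P\to P_0$ stands for a sequence of admissible operators converging in $C^\infty$ to an admissible one, and $\delta$ is then a sequence of non-negative numbers tending to $0$. Statements are meant for large values of the index. Constants and neighborhoods do not depend on it.

A sequence of functions is $\Od$ on a set if, for all $m$ and all $\mu<1$, its derivatives of order at most $m$ are bounded there by $C_{m,\mu}\delta^\mu$. If the functions depend linearly on $f$, we allow a factor $\|f\|_{C^{N'}}$ with $N'=N'(m,\mu)$. For a sequence bounded in $C^\infty$ on a Lipschitz domain, it is enough to check this in a weak norm, by Lemma~\ref{l_interp} in the appendix. We call that step \emph{interpolation}.

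\begin{lemma}\label{l_back}
Let $P\to P_0$, and let $K$ be a compact future set for $g_0$. Suppose that in a neighborhood of $K$ we have $Pv=\Od$, $v|_\Sigma=0$, and $v=\Od$ for $t\ge T_1$. Then $v=\Od$ in a smaller neighborhood of $K$.
\end{lemma}

\begin{proof}
Let $\chi_1(t)$ equal $1$ for $t\le T_1$ and $0$ near $T$. Let $\chi$ be supported in the given neighborhood and equal $1$ near $K$. Solve $Pv'=\chi P(\chi_1v)$ with $v'=0$ on $\Sigma$ and near $t=T$. The source is $\Od$, hence so is $v'$. By semicontinuity and the finite speed of propagation, $v'=\chi_1v$ near $K$.
\end{proof}

\subsection{Gauge invariance}
A \emph{gauge} on an open set $\mathcal U\subset M$ is a triple $\G=(\Psi,\kappa,\theta)$, where $\Psi:\mathcal U\to M$ is a smooth embedding, and $\kappa\ne0$ and $\theta>0$ are smooth functions on $\mathcal U$. We require that $\Psi(x)=x$ and $\kappa(x)=1$ whenever $x$ or $\Psi(x)$ belongs to $\Sigma\cup\{t\ge T_1\}$, and that $\theta=1$ for $t\ge T_1$. Gauges act by
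\[
\G\tilde P=\theta\,\kappa^{-1}(\Psi^*\tilde P)\,\kappa ,
\]
and they can be composed and inverted. If $\tilde P\tilde u=0$, then $\kappa^{-1}\tilde u\circ\Psi$ is annihilated by $\G\tilde P$, and it agrees with $\tilde u$ on $\Sigma$ and for $t\ge T_1$.

If we write
\begin{equation}\label{kappa}
\theta=e^{2\varphi},\qquad \kappa=e^{-\frac{n-1}2\varphi+\i\psi},
\end{equation}
with $\varphi$ real and $\psi$ complex, then $\G\tilde P=P_{\hat g,\hat A,\hat q}$, where
\begin{equation}\label{hat}
\begin{gathered}
\hat g=e^{-2\varphi}\Psi^*\tilde g,\qquad \hat A=\Psi^*\tilde A-\d\psi,\\
\hat q=e^{2\varphi}\Big(\Psi^*\tilde q+e^{\frac{n-1}2\varphi}\,\Box_{\Psi^*\tilde g}\,e^{-\frac{n-1}2\varphi}\Big).
\end{gathered}
\end{equation}
Since $\kappa=1$ on $\Sigma$, the DN map of the new triple is
\begin{equation}\label{hatDN}
\hat\Lambda f=e^{\varphi}\Big(\tilde\Lambda f+\frac{n-1}2(\partial_\nu\varphi)f\Big),
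\end{equation}
with $\nu$ the normal for $\Psi^*\tilde g$. Thus the DN map is preserved when $\varphi=\partial_\nu\varphi=0$ on $\Sigma$, and then $\psi=0$ on $\Sigma$ as well. These are the transformations of \cite[section~2.2]{SY}, written for dimension $1+n$. We work with the larger class of gauges until the last step.

\subsection{A wave gauge}
Let $\nabla$ be the connection of a fixed auxiliary Riemannian metric. The next lemma removes the zeroth order part and the real first order part of the difference of two nearby operators.

\begin{lemma}\label{l_gauge}
Let $P_0$ be admissible and let $0<t_0<T_1$. There are $k_1$ and $\epsilon_1>0$ with the following property. If $P$ and $P'$ are $\epsilon_1$-close to $P_0$ in $C^{k_1}$ and coincide for $t\ge T_1$, then there is a gauge $\G$ on $\{t\ge t_0\}$ such that $\hat P=\G P'$ satisfies
\begin{equation}\label{form}
\hat P-P=h^{jk}\nabla_j\nabla_k+\i b^j\nabla_j,\qquad h,\,b\ \text{real},\qquad g_{jk}h^{jk}=0 .
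\end{equation}
The gauge depends continuously on $(P,P')$ in $C^\infty$, and it is arbitrarily $C^1$-close to the trivial one if $\epsilon_1$ is small. It is trivial on any open future set of $g'$ on which $P'=P$.
\end{lemma}

\begin{proof}
Write $P=g^{jk}\nabla_j\nabla_k+B^j\nabla_j+c$, and similarly for $P'$. We look for $X=\Psi^{-1}$ and $\beta=\kappa\circ X$. For any function $v$,
\[
\beta^{-1}P'(\beta\,v\circ X)=G^{lm}(\nabla_l\nabla_mv)\circ X+V^l(\nabla_lv)\circ X+\beta^{-1}(P'\beta)\,v\circ X,
\]
where $G^{lm}=g'^{jk}\partial_jX^l\,\partial_kX^m$ and
\[
V^l=g'^{jk}(\nabla\d X)^l_{jk}+\big(B'^j+2g'^{jk}\beta^{-1}\partial_k\beta\big)\partial_jX^l .
\]
Set $e=(g_{lm}\circ X)G^{lm}/(n+1)$, and consider the system
\begin{equation}\label{system}
\Re V=e\,(\Re B)\circ X,\qquad P'\beta=e\,(c\circ X)\,\beta,
\end{equation}
with $X=\Id$ and $\beta=1$ on $\Sigma$ and for $t\ge T_1$. If $X$ is $C^1$-close to the identity and \eqref{system} holds, then \eqref{form} holds with $\theta=1/(e\circ\Psi)$.

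Write $X=\exp Y$ with $Y$ a small vector field, and let $W=(Y,\beta-1)$. Then \eqref{system} becomes a semilinear system
\[
g'^{jk}\nabla_j\nabla_kW=\mathcal N(x,W,\nabla W),\qquad W|_\Sigma=0,\qquad W|_{t\ge T_1}=0 .
\]
The term $\mathcal N(x,0,0)$ vanishes where $P'=P$, and it is small with $P'-P$. Move the linear part of $\mathcal N$ to the left, and solve backward in time. The linear solution operator maps $H^k$ to $H^{k+1}$, and $H^k$ is an algebra for $k>(n+1)/2$. So the contraction principle gives a small solution in $H^{k+1}$, for a fixed large $k$. The usual higher energy estimates give smoothness and continuous dependence. The last statement follows from the finite speed of propagation for the backward problem.
\end{proof}

\section{First fronts}\label{sec_fronts}

We use waves produced by switching on the boundary data along a spacelike cut of $\Sigma$. Such waves develop caustics and reflect. We show that the cut can be chosen so that neither effect is present when the wave first reaches a given point.

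Let $P\to P_0$, and let $p\in M$ satisfy $s_0:=\tau_{g_0}(p)>0$. Fix $y_0\in\Sigma\cap J_{g_0}^-(p)$ with $t(y_0)=s_0$. Choose $\varrho\in C^\infty(\Sigma)$ positive except for a non-degenerate zero at $y_0$, and $\varrho_1,\dots,\varrho_n\in C^\infty(\Sigma)$ which form coordinates near $y_0$. For small $\zeta\in\R^n$, define on $\Sigma$
\[
\ell=\ell_\zeta=t-\varrho+\sum\zeta_j\varrho_j .
\]
For a real function $\phi$, we write
\[
L=g^{jk}(\partial_j\phi)\partial_k,\qquad \mathcal T=2L+(P\phi-c\phi),\qquad c=P1 .
\]

\begin{lemma}\label{l_front}
Let $I$ be a small enough compact interval centered at $s_0$. If the neighborhood $U$ of $p$ and $|\zeta|$ are then small enough, there are a convergent sequence of real functions $\phi\in C^\infty(U)$ and a bounded sequence $a\in C^\infty(U\times I)$ with the following properties.
\begin{enumerate}[{\rm(a)}]
\item $L\phi=0$ and $Z\phi\ge1/C$. The values of $\phi$ lie in the middle third of $I$. On $\Sigma$ we have $\phi=\ell$ and $a=1$.
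\item $Pa(\cdot,\sigma)=0$ where $\phi\ge\sigma$, and $\mathcal Ta(\cdot,\sigma)=0$ where $\phi=\sigma$. Moreover, $|a-a_*|\le|a_*|/2$ for a constant $a_*\ne0$.
\item If $F'\in C_0^\infty(I)$ and $F=0$ to the left of $I$, then
\begin{equation}\label{rep}
u^{F(\ell)}(x)=\int_{-\infty}^{\phi(x)}F'(\sigma)a(x,\sigma)\,\d\sigma,\qquad x\in U.
\end{equation}
\item For $\zeta=0$, the limit of $\phi$ is at most $\tau_{g_0}$, with equality at $p$. As $\zeta$ varies, the limits of $\d\phi(p)$ cover an open set of null directions of $g_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with the geometry of $g_0$. If $p\in\Sigma$, then $y_0=p$ and we set $\gamma=\{p\}$. Otherwise, let $\gamma$ be a causal curve from $y_0$ to $p$. It meets $\Sigma$ only at $y_0$, by the maximality of $t(y_0)$.

Let $S=\Sigma\cap\{t=s_0\}$. There is no timelike curve from $S$ to $p$, even in an extension of $M$. Indeed, we could move its initial point to the future along $\Sigma$, and its part after its last point on $\Sigma$ would then contradict the definition of $s_0$. By \cite[Theorem~10.51]{ON}, $\gamma$ is a null geodesic normal to $S$, with no focal points of $S$ before $p$. The two future null normals of $S$ at $y_0$ are transversal to $\Sigma$, and only one of them points inward. Hence $\gamma$ is determined by $y_0$. Since $\ell_0<t$ away from $y_0$, we get
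\begin{equation}\label{thin}
J^-(p)\cap J^+(\{\ell_0\ge s_0\})=\gamma .
\end{equation}

The cut $S_0=\{\ell_0=s_0\}$ is tangent to $S$ at $y_0$ and bends to the future. Consider normal fields $Y$ along $\gamma$, modulo $\dot\gamma$, which vanish at a given point of $\gamma$. On them, the index form of $S$ is non-negative, and that of $S_0$ exceeds it by a positive definite form in $Y(y_0)$. An $S_0$-Jacobi field of this kind has index zero, so it vanishes at $y_0$. Its initial condition then forces its derivative to vanish there too. Thus $S_0$ has no focal points on $\gamma$, the endpoint $p$ included.

From each $y\in\Sigma$ near $y_0$, issue the future pointing null geodesic which enters $M$ and whose covector restricts to $\d\ell(y)$ on $T_y\Sigma$, up to sign. Since there are no focal points, these geodesics foliate a neighborhood $W$ of $\gamma$. This remains true for small $\zeta$ and for $g$ close to $g_0$. Extending $\ell$ as a constant along them gives a solution $\phi$ of $L\phi=0$ in $W$, continuous in $(g,\zeta)$. It satisfies $Z\phi>0$, so it does not decrease along causal curves in $W$. By construction,
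\begin{equation}\label{supp}
W\cap\{\phi\ge\sigma\}\subset J^+(\{\ell\ge\sigma\}).
\end{equation}
This proves the first part of (d), as $\ell_0\le t$. Any null geodesic through $p$ close to $\gamma$ belongs to our family for a suitable small $\zeta$, which proves the second part.

Fix a neighborhood $W'\Subset W$ of $\gamma$. By \eqref{thin} and semicontinuity, if $I$, $U\subset W'$ and $\zeta$ are small, then
\begin{equation}\label{thin2}
J^-(U)\cap J^+(\{\ell\ge\min I\})\subset W'.
\end{equation}
Therefore $U\cap J^+(\{\ell\ge\sigma\})=U\cap\{\phi\ge\sigma\}$ for $\sigma\in I$.

Next, solve the transport equations
\[
\mathcal Ta^{(0)}=0,\quad a^{(0)}|_\Sigma=1;\qquad \mathcal Ta^{(l+1)}=-Pa^{(l)},\quad a^{(l+1)}|_\Sigma=0
\]
in $W$. Note that $a^{(0)}$ has no zeros. By Borel's lemma, with cutoffs independent of the index and of $\zeta$, there is a function
\[
a'(x,\sigma)\sim\sum_{l\ge0}a^{(l)}(x)\frac{(\phi(x)-\sigma)^l}{l!}
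\]
equal to $1$ on $\Sigma$. On $\{\phi=\sigma\}$ we have $\mathcal Ta'=0$, and $Pa'$ vanishes there to infinite order. Take $\chi\in C_0^\infty(W)$ equal to $1$ on $W'$, and let $v(\cdot,\sigma)$ solve
\[
Pv=-\chi\,\mathbf 1_{\{\phi\ge\sigma\}}Pa',\qquad v|_\Sigma=0,\qquad v=0\ \text{near }t=0 .
\]
The source is smooth in $(x,\sigma)$, hence so is $v$. By \eqref{supp}, $v=0$ in $U\cap\{\phi<\sigma\}$. Therefore $a=a'+v$ satisfies the equations in (b). The last part of (b) holds after shrinking $I$, $U$ and $\zeta$, since $a(x,\phi(x))=a^{(0)}(x)$.

Finally, $L\phi=0$ implies
\[
P\int_{-\infty}^{\phi}F'a'\,\d\sigma=\int_{-\infty}^{\phi}F'Pa'\,\d\sigma+F'(\phi)\,(\mathcal Ta')|_{\sigma=\phi}.
\]
So $\chi\int_{-\infty}^\phi F'a'\,\d\sigma+\int F'v\,\d\sigma$ solves the mixed problem for $u^{F(\ell)}$, up to errors supported in $J^+(\{\ell\ge\min I\})\setminus W'$. By \eqref{thin2}, those errors do not affect $U$. This proves (c).
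\end{proof}

Part (d) shows that $\F_s$ is open and dense in $K_s$ for $0<s<T$.

The next lemma says that fronts and amplitudes can be read from the waves with almost no loss in the exponent.

\begin{lemma}\label{l_read}
Let $(\phi,a)$ and $(\hat\phi,\hat a)$ be given by Lemma~\ref{l_front} for two sequences $P$ and $\hat P$, with the same $\ell$, $U$ and $I$. Suppose that $u^{F(\ell)}-\hat u^{F(\ell)}=\Od$ near a point of $U$, for $F$ as in {\rm(c)}. Then near that point, $\phi-\hat\phi=\Od$, and $a-\hat a=\Od$ for $\sigma\in I$ with $\sigma\le\phi$.
\end{lemma}

\begin{proof}
Fix $x$ near the given point, and let $z=\min\{\phi(x),\hat\phi(x)\}$. Use \eqref{rep} with $F'$ supported in $(\min I,z)$. By interpolation in $\sigma$ on this interval, whose length is bounded below, $a(x,\cdot)-\hat a(x,\cdot)=\Od$ on $[\min I,z]$.

Now fix $F$ with $F'=1$ on the middle third of $I$. Then \eqref{rep} shows that the integral of either $a(x,\cdot)$ or $\hat a(x,\cdot)$ between $\phi(x)$ and $\hat\phi(x)$ is $\Od$. By (b), its modulus is at least $|\phi(x)-\hat\phi(x)|/C$. This bounds $|\phi-\hat\phi|$, and then also $|a-\hat a|$ for $z\le\sigma\le\phi(x)$. The bounds are uniform in $x$, and interpolation in $(x,\sigma)$ gives the derivatives.
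\end{proof}

\section{Interior stability}\label{sec_int}

Let $B_0,B_1,\dots$ be positive numbers, and fix a nowhere vanishing conormal $\omega$ to $\Sigma$. We say that a smooth admissible triple satisfies the \emph{a priori bounds up to order $k$} if $g^{-1}(\d t,\d t)\le-1/B_0$ in $M$, $g^{-1}(\omega,\omega)\ge1/B_0$ on $\Sigma$, and the $C^j$ norms of $g,g^{-1},A,q$ are at most $B_j$ for $j\le k$.

\begin{thm}\label{thm1}
Fix $P_*$ satisfying \eqref{obs}, the numbers $B_j$, integers $N\ge1$ and $m\ge0$, and numbers $s\in(0,T_1]$ and $\mu\in(0,1)$. There exist $k$ and $C$ such that the following holds. Let $(g,A,q)$ and $(\tilde g,\tilde A,\tilde q)$ satisfy the a priori bounds up to order $k$, let their operators equal $P_*$ for $t\ge T_1$, and let $\delta$ be given by \eqref{delta}.
\begin{enumerate}[{\rm(a)}]
\item In a neighborhood of $K_s=K_s(g)$, there are an embedding $\Psi$ into $M$, a real function $\varphi$ and a complex function $\psi$, with
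\[
\Psi=\Id,\qquad \varphi=\partial_\nu\varphi=\psi=0\qquad\text{on }\Sigma,
\]
such that the triple \eqref{hat} satisfies
\[
\|g-\hat g\|_{C^m(K_s)}+\|A-\hat A\|_{C^m(K_s)}+\|q-\hat q\|_{C^m(K_s)}\le C\delta^\mu .
\]
This transformation is trivial for $t\ge T_1$, and the $C^m(K_s)$ norms of $\Psi$, $(\d\Psi)^{-1}$, $\varphi$ and $\psi$ are at most $C$.
\item If in addition $A=\tilde A=0$ and $q=\tilde q=0$, then
\[
\|g-\Psi^*\tilde g\|_{C^m(K_s)}\le C\delta^\mu .
\]
\end{enumerate}
\end{thm}

We make several comments.
\begin{enumerate}[(i)]
\item There is no condition on the null geodesics for $t<T_1$, nor on the convexity of $\Sigma$. The coefficients are unknown up to $\Sigma$, and $\partial_t$ need not be timelike.
\item The $H^1\to L^2$ norm of $\Lambda-\tilde\Lambda$ dominates $\delta$, so it can be used instead. As noted in \cite{SY}, $\Lambda$ is not necessarily continuous with respect to $g$ in that norm. For large $N$, on the other hand, the energy estimates bound $\delta$ by a $C^m(M)$ norm of $P-\tilde P$. No exponent $\mu>1$ is therefore possible.
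\item The order $k$ may depend on the numbers $B_j$. In particular, the estimate is uniform on bounded subsets of $C^\infty$ on which admissibility is uniform.
\end{enumerate}

We derive Theorem~\ref{thm1} at the end of this section from the following statement, which does not involve \eqref{obs}.

\begin{thm}\label{thm2}
Let $P\to P_0$ and $\tilde P\to\tilde P_0$, with $P=\tilde P$ for $t\ge T_1$. Assume that
\begin{equation}\label{data}
u^f-\tilde u^f=\Od\quad\text{on }\{t\ge T_1\}.
\end{equation}
Then for every $s\in(0,T_1]$ there is a sequence of gauges $\G$ on a neighborhood of $K_s(g_0)$ such that $\G\tilde P-P=\Od$ there. It converges in $C^\infty$ to a gauge which maps $K_s(g_0)$ onto $K_s(\tilde g_0)$.
\end{thm}

From now on, $\tau$, $K_s$, $\F_s$ and $Z$ refer to $g_0$, and $\tilde K_s$, $\tilde\F_s$ refer to $\tilde g_0$.

\subsection{The estimate near one point}
The following lemma is the core of the proof.

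\begin{lemma}\label{l_local}
Let $P\to P_0$ and $\hat P\to\hat P_0$ satisfy \eqref{form}. Let $(\phi_\alpha,a_\alpha)$ and $(\hat\phi_\alpha,\hat a_\alpha)$ be given by Lemma~\ref{l_front} for finitely many functions $\ell_\alpha$, with common $U$, $I$ and $Z$. Assume that in $U$,
\begin{equation}\label{general}
|h|\le C\sum_\alpha|h(\d\phi_\alpha,\d\phi_\alpha)|,\qquad |b|\le C\sum_\alpha|b\phi_\alpha| .
\end{equation}
Let $p\in U$ with $t(p)<T$, and let $\vartheta$ be smooth near $p$, with $\d\vartheta$ timelike for $g_0$ and $Z\vartheta>0$. Suppose that $u^{F(\ell_\alpha)}-\hat u^{F(\ell_\alpha)}=\Od$ near every point where $\vartheta>\vartheta(p)$. Then $\hat P-P=\Od$ near $p$.
\end{lemma}

\begin{proof}
We often omit $\alpha$. Set $\eta=\phi-\hat\phi$. By Lemma~\ref{l_read}, $\eta=\Od$ near every point where $\vartheta>\vartheta(p)$. The functions $\eta$ are uniformly Lipschitz, so $\eta(p)\to0$.

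We first match the two fronts. Use coordinates $(z,y)$ in which $z=\hat\phi$ and $y$ is constant along $Z$, and define
\[
\Phi(z,y)=(z+\eta(z,y),\,y).
\]
The map $\Phi$ sends a small neighborhood of $p$ into $U$, it satisfies $\hat\phi\circ\Phi=\phi$, and it is the identity on $\Sigma$. Set
\[
w(x,\sigma)=a(x,\sigma)-\hat a(\Phi(x),\sigma),\qquad \sigma\in I,\quad \sigma\le\phi(x).
\]
Then $w=\eta=0$ on $\Sigma$. By Lemma~\ref{l_read}, $w=\Od$ near every point where $\vartheta>\vartheta(p)$.

Next we derive three pointwise inequalities. The two eikonal equations give
\[
h(\d\phi,\d\phi)=\hat g^{-1}(\d\phi,\d\phi)=\hat g^{-1}(\d\eta,\d\phi+\d\hat\phi).
\]
So by \eqref{general},
\begin{equation}\label{i1}
|h|\le CR,\qquad\text{where }R=\sum_\alpha\big(|\eta_\alpha|+|\d\eta_\alpha|\big).
\end{equation}

In the coordinates $(z,y)$, write $P=g^{jk}\partial_j\partial_k+B^j\partial_j+c$. By \eqref{form} and \eqref{i1}, the coefficients of $\hat P$, evaluated at $\Phi(x)$, are
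\begin{equation}\label{coef}
g^{jk}+O(R),\qquad B^j+\i b^j+O(R),\qquad c+O(R),
\end{equation}
where the right-hand sides are evaluated at $x$. We have $\d\Phi=\Id+O(R)$, and second derivatives of $\Phi$ enter $P(\hat a\circ\Phi)$ only through $g^{jk}\partial_j\partial_k\eta=\Box_g\eta+O(R)$. Since $(\hat P\hat a)\circ\Phi=0$ and $Pa=0$ for $\phi\ge\sigma$, the chain rule gives
\begin{equation}\label{i2}
|Pw|\le C\big(|\Box_g\eta|+|b|+R\big)\qquad\text{for }\phi\ge\sigma .
\end{equation}

On $\{\phi=\sigma\}$, since $\phi=z+\eta$, the transport equation for $a$ reads
\[
2La+\big(\Box_g\eta+B^z\big)a=O(R).
\]
By \eqref{coef}, the transport equation for $\hat a$, evaluated at $\Phi(x)$, reads
\[
2L(\hat a\circ\Phi)+\big(B^z+\i\,b\phi\big)\,\hat a\circ\Phi=O(R).
\]
Subtracting, we get
\[
(\Box_g\eta-\i\,b\phi)\,a=-2Lw+O(R+|w|).
\]
Here $\Box_g\eta$ and $b\phi$ are real, and $|a|$ is bounded below. Therefore
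\begin{equation}\label{i3}
|\Box_g\eta|+|b\phi|\le C\big(|Lw|+|w|\big)\big|_{\sigma=\phi}+CR .
\end{equation}

It remains to close the system by an energy estimate. In fixed coordinates near $p$, let
\[
D=\{x\in M:\ -r+|x-p|^2\le\vartheta(x)-\vartheta(p)\le r\},\qquad \Gamma=D\cap\{\vartheta=\vartheta(p)+r\},
\]
with $r>0$ so small that the lower boundary of $D$ is spacelike. Then $D$ is a neighborhood of $p$. Let $D_\sigma=D\cap\{\phi\ge\sigma\}$. If $v$ is smooth in $D_\sigma$ and vanishes on $\Sigma$, then for large $\lambda$,
\begin{equation}\label{energy}
\begin{split}
\lambda\int_{D_\sigma}e^{2\lambda\vartheta}\big(|\d v|^2+|v|^2\big)&+\int_{D\cap\{\phi=\sigma\}}e^{2\lambda\vartheta}\big(|Lv|^2+|v|^2\big)\\
&\le\frac C\lambda\int_{D_\sigma}e^{2\lambda\vartheta}|Pv|^2+C_\lambda\|v\|^2_{C^1(\Gamma\cap D_\sigma)} ,
\end{split}
\end{equation}
with $C$ independent of $\lambda$ and $\sigma$. To see this, apply the divergence theorem to $e^{2\lambda\vartheta}\,\mathbb T_{jk}Z^k$, where
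\[
\mathbb T_{jk}=\Re(\partial_jv\,\partial_k\bar v)-\tfrac12g_{jk}\big(g^{-1}(\d v,\d\bar v)+|v|^2\big).
\]
The derivative of the weight produces the first term of \eqref{energy}, which absorbs the lower order terms. The flux through $\Sigma$ vanishes, because $Z$ is tangent to $\Sigma$ and $v=0$ there. The lower boundary of $D$ and the null surface $\{\phi=\sigma\}$ are past boundaries of $D_\sigma$, so the fluxes through them have the favorable sign. The second of these dominates $|Lv|^2+|v|^2$.

Let $\|\cdot\|$ be the norm of $L^2(D,e^{2\lambda\vartheta}\d x)$, and set
\[
E=R+|b|+\sum_\alpha|\Box_g\eta_\alpha| .
\]
Let $\varepsilon$ be the sum of the $C^1$ norms of all the $\eta_\alpha$ and $w_\alpha(\cdot,\sigma)$ over $\Gamma$, the latter taken where $\phi_\alpha\ge\sigma$ and maximized in $\sigma$. We know that $\varepsilon=\Od$.

Apply \eqref{energy} to $w_\alpha(\cdot,\sigma)$, use \eqref{i2}, and integrate over $\sigma\in I$. The surfaces $\{\phi_\alpha=\sigma\}$ foliate $D$, so
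\[
\big\|\,(|L_\alpha w_\alpha|+|w_\alpha|)|_{\sigma=\phi_\alpha}\big\|^2\le C\lambda^{-1}\|E\|^2+C_\lambda\varepsilon^2 .
\]
Apply \eqref{energy} also to $\eta_\alpha$, with $\sigma=\min I$, so that $D_\sigma=D$. This gives
\[
\|R\|^2\le C\lambda^{-2}\|E\|^2+C_\lambda\varepsilon^2 .
\]
By \eqref{i3} and \eqref{general}, these two estimates imply $\|E\|^2\le C\lambda^{-1}\|E\|^2+C_\lambda\varepsilon^2$. Fix $\lambda$ large, and conclude that $\|E\|\le C\varepsilon$. By \eqref{i1}, the $L^2(D)$ norms of $h$ and $b$ are $\Od$. Interpolation completes the proof.
\end{proof}

\subsection{Extension of an equivalence}
We say that $P_0$ and $\tilde P_0$ are \emph{equivalent over $s$} if there is a gauge $\G$ on $\F_s$ with $\Psi(\F_s)=\tilde\F_s$ and $\G\tilde P_0=P_0$. The relation is symmetric. Such a map $\Psi$ is conformal and fixes $\Sigma$, so it preserves the function $\tau$. It therefore restricts to an equivalence over any larger $s$.

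\begin{lemma}\label{l_ext}
Let $P_0=\tilde P_0$ for $t\ge T_1$, and let $s\in(0,T_1]$. An equivalence over $s$ is unique if it exists. It extends to a gauge on a neighborhood of $K_s$, with $\Psi(K_s)=\tilde K_s$.
\end{lemma}

\begin{proof}
For a smooth solution $v$ of $P_0v=0$ in $M$, let $\tilde v$ be the solution of $\tilde P_0\tilde v=0$ which equals $v$ on $\Sigma$ and for $t\ge T_1$. The map $v\mapsto\tilde v$ is a linear bijection between the two spaces of solutions. Since $\F_s$ is a future set, uniqueness for the backward problem gives
\begin{equation}\label{vv}
\tilde v\circ\Psi=\kappa v\quad\text{in }\F_s .
\end{equation}

Given $x,\tilde x\in M$, we claim that there are solutions $v_0,\dots,v_{n+1}$ with $v_0(x)\ne0$ and $\tilde v_0(\tilde x)\ne0$, such that
\[
\pi=\big(\Re(v_j/v_0)\big)_{j=1}^{n+1},\qquad \tilde\pi=\big(\Re(\tilde v_j/\tilde v_0)\big)_{j=1}^{n+1}
\]
are local coordinates at $x$ and at $\tilde x$, respectively. Solving a Cauchy problem in an extension of $M$, we can prescribe the $1$-jet of a solution at a point. So the conditions at $x$ and those at $\tilde x$ can be satisfied separately. Each set of conditions says that a real polynomial in the jets does not vanish. Hence both hold at a generic point of the line joining the two choices. By \eqref{vv}, $\tilde\pi\circ\Psi=\pi$ wherever both sides are defined.

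It follows that the set where the maps $\Psi$ of two equivalences agree is open, as well as closed. It contains $\F_s\cap\{t\ge T_1\}$, which meets every component of $\F_s$. So $\Psi$ is unique, and it determines $\kappa$ and $\theta$.

Now let $x\in K_s$. If $t(x)>T_1$, the gauge extends trivially near $x$, so assume $t(x)\le T_1$. Let $\tilde x\in\tilde K_s$ be a cluster point of $\Psi$ at $x$. If $x\in\Sigma$ or $t(x)=T_1$, we take $\tilde x=x$, approaching $x$ from the future along $Z$. Choose $\pi$ and $\tilde\pi$ as above. Then $\pi(x)=\tilde\pi(\tilde x)$, and $\tilde\pi^{-1}\circ\pi$ is a local diffeomorphism taking $x$ to $\tilde x$.

Take a small flow box $\mathcal B$ of $Z$ around $x$, so thin that its top lies in $\F_s$. Then $\mathcal B\cap\F_s$ is connected. The set on which $\Psi=\tilde\pi^{-1}\circ\pi$ is non-empty, open and closed in it. Hence $\tilde\pi^{-1}\circ\pi$ extends $\Psi$ smoothly to $\mathcal B$, and $(\tilde v_0\circ\Psi)/v_0$ extends $\kappa$. These extensions are trivial on $\Sigma$ and for $t\ge T_1$, because $\tilde v_j=v_j$ there.

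The same argument applies to $\Psi^{-1}$. Thus $\Psi:K_s\to\tilde K_s$ is a bijection with invertible differential. Glue the local extensions by a partition of unity. For $\Psi$, do this in a Euclidean space containing an extension of $M$, and project back. The result is an embedding near $K_s$, trivial on $\Sigma$ and for $t\ge T_1$. Finally, extend $\theta$ by $(n+1)\theta=g_0^{jk}(\Psi^*\tilde g_0)_{jk}$.
\end{proof}

\subsection{Continuation backward in time}

\begin{prop}\label{p_step}
Under the assumptions of Theorem~\ref{thm2}, suppose that $P_0$ and $\tilde P_0$ are equivalent over some $s\in(0,T_1]$. Then the conclusion of Theorem~\ref{thm2} holds for this $s$, and $P_0$ and $\tilde P_0$ are equivalent over some smaller $s$.
\end{prop}

\begin{proof}
We first reduce to the form \eqref{form}. Let $\G^0$ be the extension given by Lemma~\ref{l_ext}. The operator $\G^0\tilde P_0-P_0$ vanishes to infinite order on $K_s$. So we can fix a cutoff $\chi$, equal to $1$ near $K_s$, for which $\chi(\G^0\tilde P_0-P_0)$ is as small as we like in $C^{k_1}$. Set
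\[
P'=P+\chi(\G^0\tilde P-P).
\]
Apply Lemma~\ref{l_gauge} to $P$ and $P'$, with $t_0=s/2$. We obtain a sequence $\hat P\to\hat P_0$ on $\{t\ge s/2\}$ satisfying \eqref{form}. Near $K_s$ we have $\hat P=\G\tilde P$, for a convergent sequence of gauges $\G$. The limit gauge in Lemma~\ref{l_gauge} is trivial on $K_s$. Hence $\hat P_0=P_0$ on $K_s$, and $K_s$ is a future set for $\hat g_0$, being the preimage of $\tilde K_s$.

By semicontinuity, there is $s_1\in(3s/4,s)$ such that, for $f$ supported in $\{t\ge s_1\}$, the wave $\tilde u^f$ is supported in the image of the neighborhood on which $\hat P=\G\tilde P$. For such $f$, the wave $\hat u^f$ is $\kappa^{-1}\tilde u^f\circ\Psi$ extended by zero. So by \eqref{data},
\begin{equation}\label{data2}
u^f-\hat u^f=\Od\quad\text{on }\{t\ge T_1\}.
\end{equation}

Next we choose the fronts. Let $p\in K_s$. Causal curves of $g_0$ or $\hat g_0$ starting on $\Sigma\cap\{t\ge s\}$ stay in $K_s$, where the two metrics coincide. Hence Lemma~\ref{l_front} applies at $p$ to both $P$ and $\hat P$, with the same $y_0$ and the same family $\ell_\zeta$. We take $I$ and $\zeta$ so small that the functions $F(\ell_\zeta)$ are supported in $\{t\ge s_1\}$. By part (d) of that lemma and Lemma~\ref{l_alg}, we can select finitely many $\ell_\alpha$ in this family so that \eqref{general} holds in a neighborhood $U$ of $p$. These neighborhoods cover $K_s$, hence also $K_{s_2}$ for some $s_2\in(s_1,s)$.

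Call a point \emph{good} if $\hat P-P=\Od$ in some neighborhood of it, and \emph{bad} otherwise. The bad points form a closed subset of $\{t\le T_1\}$. We claim that every point of $\F_{s_2}$ is good.

Suppose that $p_1\in\F_{s_2}$ is bad. Choose $\epsilon>0$ with $\epsilon T<\tau(p_1)-s_2$, and set $\Theta=\tau+\epsilon t$. This function is upper semicontinuous, and it increases along causal curves in $\F_0$. The set $\{\Theta\ge\Theta(p_1)\}$ is compact and contained in $\F_{s_2}$. Let $p$ maximize $\Theta$ among the bad points of this set.

For every $r>0$, the set $\{\Theta\ge\Theta(p)+r\}$ is a compact future set consisting of good points. For $f$ supported in $\{t\ge s_1\}$, we have
\[
P(u^f-\hat u^f)=(\hat P-P)\hat u^f=\Od
\]
near that set. By \eqref{data2} and Lemma~\ref{l_back}, $u^f-\hat u^f=\Od$ near every point where $\Theta>\Theta(p)$.

By Lemma~\ref{l_front}(d), there is a smooth function $\phi_0\le\tau$ near $p$, equal to $\tau$ at $p$, with null differential and $Z\phi_0>0$. Then $\vartheta=\phi_0+\epsilon t$ has timelike differential, and $\vartheta>\vartheta(p)$ implies $\Theta>\Theta(p)$. The point $p$ lies in one of the neighborhoods $U$, so Lemma~\ref{l_local} shows that it is good. This contradiction proves the claim.

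By compactness, $\G\tilde P-P=\Od$ in a neighborhood $\mathcal O$ of $K_s$. The limit gauge transforms $\tilde P_0$ into $P_0$ in $\mathcal O$, and it maps $\mathcal O$ conformally onto a neighborhood of $\tilde K_s$. For $s'<s$ close to $s$, these two neighborhoods contain $K_{s'}$ and $\tilde K_{s'}$. The causal curves starting on $\Sigma\cap\{t>s'\}$ then correspond to each other, so $\F_{s'}$ is mapped onto $\tilde\F_{s'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The operators $P_0$ and $\tilde P_0$ are equivalent over $T_1$, by the trivial gauge. Let $s_*$ be the infimum of the $s>0$ over which they are equivalent, and suppose that $s_*>0$. By the uniqueness in Lemma~\ref{l_ext}, these equivalences glue to an equivalence over $s_*$. Proposition~\ref{p_step} then contradicts the definition of $s_*$. Hence $s_*=0$, and Proposition~\ref{p_step} applies to every $s\in(0,T_1]$.
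\end{proof}

\subsection{Proof of the stability estimate for the DN map}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that the theorem fails. Then for every $k$ there is a pair of triples satisfying the a priori bounds up to order $k$ for which the conclusion fails with $C=k$. This sequence of pairs is bounded in $C^\infty$. Passing to a subsequence, we have $P\to P_0$ and $\tilde P\to\tilde P_0$. Also $\delta\to0$, since otherwise the trivial transformation would satisfy the conclusion for some large $k$. It is enough to find a convergent sequence of transformations of the required kind on a neighborhood of $K_s(g_0)$, for which the errors are $\Od$. Indeed, that neighborhood eventually contains $K_s(g)$.

By \eqref{delta} and interpolation,
\begin{equation}\label{DNsmall}
(\Lambda-\tilde\Lambda)f=\Od\quad\text{on }\Sigma,\qquad f\in C_0^\infty((0,T)\times\partial\Omega).
\end{equation}
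For $t\ge T_1$, the function $v=u^f-\tilde u^f$ solves $P_*v=0$, vanishes on $\Sigma$, and has normal derivative $(\Lambda-\tilde\Lambda)f$. It depends only on the values of $f$ for $t\le T_1$, so we may cut $f$ off near $t=T$. Then \eqref{obs}, \eqref{DNsmall} and interpolation give \eqref{data}.

Apply Theorem~\ref{thm2} with $s/2$ in place of $s$. We get gauges $\G$ such that $\hat P=\G\tilde P$ satisfies $\hat P-P=\Od$ near $K_{s/2}$. The flow of $Z$ deforms $\F_{s/2}$ into $\{t\ge T_1\}$, where $\kappa=1$. So $\kappa$ has a smooth logarithm on $\F_{s/2}$, vanishing on $\Sigma$ and for $t\ge T_1$. We can therefore define $\varphi$ and $\psi$ by \eqref{kappa}. It remains to normalize $\varphi$ on $\Sigma$.

Let $f$ be supported in $\{s/2<t<T\}$. The function $\hat u^f=\kappa^{-1}\tilde u^f\circ\Psi$, extended by zero, satisfies $P\hat u^f=\Od$. Hence $\hat u^f-u^f=\Od$, and so $\hat\Lambda f-\Lambda f=\Od$. Together with \eqref{hatDN} and \eqref{DNsmall}, this yields
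\begin{equation}\label{bdry}
(1-e^{-\varphi})\Lambda f+\frac{n-1}2(\partial_\nu\varphi)f=\Od\quad\text{on }\Sigma\cap\{t>s/2\}.
\end{equation}

Let $y\in\Sigma$ with $s/2<t(y)\le T_1$, and let $\Lambda_0$ be the DN map of $P_0$. By \eqref{rep} at $p=y$,
\[
\Lambda_0\big(F(\ell_0)\big)(y)=F'(t(y))\,\partial_\nu\phi(y)+O(\|F'\|_{L^1}).
\]
Here $\partial_\nu\phi(y)\ne0$, since $\d\phi(y)$ is null and its tangential part is timelike. So there is an $f$ with $f(y)=0$ and $\Lambda_0f(y)\ne0$; cutting it off near $t=T$ does not change this. Take a second function with $f(y)=1$. For these two functions, \eqref{bdry} is an invertible linear system near $y$. It shows that $\varphi$ and $\partial_\nu\varphi$ are $\Od$ on $\Sigma$ near $y$. They vanish for $t\ge T_1$.

In a product collar $\{0\le x^n<r\}$ of $\partial\Omega$, subtract from $\varphi$ the function
\[
\chi(x^n)\big(\varphi|_\Sigma+x^n(\partial_{x^n}\varphi)|_\Sigma\big),
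\]
with $\chi$ a cutoff equal to $1$ near $0$. Keep $\kappa$ fixed, and redefine $\psi$ by \eqref{kappa}. This changes $\hat P$ by $\Od$ near $K_s$, and now $\varphi=\partial_\nu\varphi=\psi=0$ on $\Sigma$. The estimate for $\hat P-P$ gives the same estimate for the triples, which proves (a).

In case (b), we have $P1=0$ and $\hat P\kappa^{-1}=0$. Thus $P(\kappa^{-1}-1)=\Od$, and Lemma~\ref{l_back} gives $\kappa-1=\Od$. Next, $\d\psi=-\hat A=\Od$, and integration along $Z$ gives $\psi=\Od$. Since $n\ge2$, \eqref{kappa} implies $\varphi=\Od$. Therefore $\Psi^*\tilde g-g=\Od$.
\end{proof}

\section{Applications and Examples}\label{sec_ex}

We list some situations covered by Theorems~\ref{thm1} and~\ref{thm2}.

\begin{example}
Let $g$ be a Lorentzian metric on $\R^{1+n}$ with $\d t$ timelike. Assume that $g$ is Minkowski and that $A=0$, $q=0$ outside $[T_0,T_1]\times\Omega$, where $\Omega$ is a closed ball of radius $\rho$. After a translation in time, $T_0>\rho$. If $T>T_1+2\rho$, then \eqref{obs} holds by the multiplier method \cite{Lions}. For $s=T_0-\rho$, the set $K_s$ contains $[T_0,T]\times\Omega$. Thus the DN map on a finite time interval determines the whole perturbation, up to gauge, with the estimate \eqref{main}. There is no restriction on the size of the perturbation, or on how its null geodesics focus.
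\end{example}

\begin{example}
Let $P_*=-\partial_t^2+\Delta_{g_*}$, with $g_*$ a Riemannian metric on $\Omega$. Then \eqref{obs} holds if $\partial\Omega$ satisfies the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR} in time less than $T-T_1$.

If $g_*$ is arbitrary, assume instead that $T-T_1>2\max_x\operatorname{dist}(x,\partial\Omega)$. Laurent and L\'eautaud \cite{LL} proved that a solution of $P_*v=0$ with zero Dirichlet data and energy at most $1$ satisfies $\|v\|_{L^2}\le C/|\log\varepsilon|$ whenever $\|\partial_\nu v\|_{L^2}\le\varepsilon<1/2$. Hence \eqref{data} holds with $1/|\log\delta|$ in place of $\delta$. The proof above then gives \eqref{main} with right-hand side $C|\log\delta|^{-\mu}$, for $\delta<1/2$. The logarithm comes only from observing the known medium.
\end{example}

\begin{example}
Suppose that the medium is known at early times rather than at late ones. The transpose of $P_{g,A,q}$ is $P_{g,-A,q}$. By Green's formula,
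\[
\int_\Sigma f'\,\Lambda f\,\d S_g=\int_\Sigma f\,\Lambda'f'\,\d S_g ,
\]
where $\Lambda'$ is the DN map of $(g,-A,q)$ for solutions vanishing near $t=T$. Assume that $g$ and $\tilde g$ induce the same measure on $\Sigma$. Then the errors \eqref{delta} for $\Lambda$ and for $\Lambda'$ are comparable, and we can apply Theorem~\ref{thm1} with time reversed. For instance, let the medium be Minkowski for a long enough initial period and arbitrary afterwards. Then it is determined with the estimate \eqref{main} on compact subsets of the region from which a signal can reach $\Sigma$ before time $T$.
\end{example}

\appendix
\section{Two elementary lemmas}

The first lemma is the interpolation inequality used throughout.

\begin{lemma}\label{l_interp}
Let $\mathcal U\subset\R^d$ be a bounded domain with the interior cone property, let $N,m\ge0$, and let $\mu<1$. There is $k$ such that if $0\le\varepsilon\le1$, $\|v\|_{C^k(\overline{\mathcal U})}\le B$, and
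\[
\Big|\int v\rho\,\Big|\le\varepsilon\|\rho\|_{C^N}\qquad\text{for all }\rho\in C_0^\infty(\mathcal U),
\]
then $\|v\|_{C^m(\overline{\mathcal U})}\le C\varepsilon^\mu$. The constant depends on $\mathcal U$ only through the size of the cone.
\end{lemma}

\begin{proof}
Choose a test function $\rho$ supported inside the cone, with integral $1$ and with vanishing moments of orders $1,\dots,l-1$. Place the cone at $x$, and test $\partial^\gamma v$, $|\gamma|\le m$, against $r^{-d}\rho((\cdot-x)/r)$, where $0<r\le1$. Taylor's formula gives
\[
|\partial^\gamma v(x)|\le C\big(\varepsilon r^{-d-N-m}+r^l\|v\|_{C^{l+m}}\big).
\]
Take $r=\varepsilon^{1/(l+d+N+m)}$, with $l$ large.
\end{proof}

The second lemma gives \eqref{general} at one point. The inequalities persist for nearby points, metrics and covectors.

\begin{lemma}\label{l_alg}
Let $g$ be a Lorentzian form on $\R^{1+n}$, $n\ge2$. Any non-empty open set of null codirections contains finitely many $\xi_\alpha$ such that
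\[
|b|\le C\sum_\alpha|\langle b,\xi_\alpha\rangle|,\qquad |h|\le C|g_{jk}h^{jk}|+C\sum_\alpha|h(\xi_\alpha,\xi_\alpha)|
\]
for all vectors $b$ and all symmetric tensors $h$.
\end{lemma}

\begin{proof}
We may take $g$ to be Minkowski and $\xi=(1,\omega)$, with $\omega$ in an open subset of $S^{n-1}$. A polynomial vanishing on that subset vanishes on the whole sphere, by analyticity. For $\langle b,\xi\rangle$, this gives $b=0$. For $h(\xi,\xi)$, separating the odd and the even parts shows that $h$ is a multiple of $g^{-1}$, so $h=0$ if its trace vanishes. Since $b$ and $h$ range over finite dimensional spaces, finitely many $\xi_\alpha$ suffice.
\end{proof}

\end{document}
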